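\documentclass[a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\renewcommand{\mod}{\operatorname{mod}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\sHom}{\operatorname{\underline{Hom}}\nolimits}
\newcommand{\End}{\operatorname{End}\nolimits}
\newcommand{\GL}{\operatorname{GL}\nolimits}
\newcommand{\soc}{\operatorname{soc}\nolimits}
\newcommand{\len}{\operatorname{length}\nolimits}
\newcommand{\cx}{\operatorname{cx}\nolimits}
\newcommand{\px}{\operatorname{px}\nolimits}
\newcommand{\op}{\operatorname{op}\nolimits}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\mathfrak{p}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
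\newtheorem*{assumption}{Assumption}

\begin{document}
\title{Linear growth of resolutions over tame algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over an algebra $\La$ of finite or tame representation
type, the Betti numbers of a module $M$ grow at most linearly whenever
$\Ext_{\La}^n(M,\La)$ vanishes for large $n$. In particular, a
selfinjective or Gorenstein algebra with a module of complexity at
least three is wild. For selfinjective algebras this was stated by
Rickard in 1990, but it has only been established under finite
generation hypotheses on cohomology. As an application, we show that
an almost split sequence over a tame selfinjective algebra has at most
five middle terms.
\end{abstract}

\maketitle

\section{Introduction}

The complexity of a module measures the polynomial rate of growth of
its minimal projective resolution. In \cite[Theorem 2]{Rickard},
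Rickard stated that a selfinjective algebra over an algebraically
closed field is of wild representation type as soon as it has a module
of complexity at least three. His proof relies on a geometric test for
wildness, and this test was later disproved by Erdmann, Skowro\'nski
and Zwara (cf.\ \cite[Section 1]{Farnsteiner}). Farnsteiner recovered
the statement for blocks of finite group schemes, by combining support
varieties with Crawley-Boevey's theorem on tame algebras (cf.\
\cite{Farnsteiner}, \cite{Crawley}).

Farnsteiner's method has since been extended in several directions.
Bergh and Solberg showed in \cite[Theorem 4.1]{BerghSolberg} that a
selfinjective algebra $\La$ is wild if it has a module $M$ for which
$\Ext_{\La}^*(M,M)$ has rate of growth at least three and is a finitely
generated module over a commutative Noetherian graded subalgebra.
Feldvoss and Witherspoon obtained versions for Hopf algebra cohomology
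and Hochschild cohomology (cf.\ \cite{FW1}, \cite{FW2}), and Bergh,
Erdmann, Plavnik and Witherspoon one for module categories over finite
tensor categories (cf.\ \cite{BEPW}). All these results need finitely
generated cohomology, and to our knowledge Rickard's statement has
remained open without it. Very recently, Chen, Chen, Wen and Xia proved
that tame algebras have representation dimension at most three (cf.\
\cite{CCWX}). This does not in itself restrict complexity: selfinjective
algebras with radical cube zero obey the same bound, and their
resolutions may grow exponentially.

In this paper, we prove Rickard's statement with no assumption on
cohomology, and we also remove the assumption that the algebra is
selfinjective. Namely, we show that an \emph{arbitrary} finite
dimensional algebra $\La$ is wild if it has a module $M$ of complexity
at least three with $\Ext_{\La}^n(M,\La)=0$ for $n \gg 0$ (Theorem
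\ref{wild}). The vanishing condition holds for all modules over a
Gorenstein algebra, and for the Gorenstein projective modules over any
algebra. It cannot be omitted. The result is a consequence of an
explicit estimate for Betti numbers (Theorem \ref{linear}). For a tame
selfinjective algebra with $s$ simple modules, the estimate reads
$$\beta_{n+2}(M) \le \beta_n(M) + 2 \sqrt{s \dim_k \sHom_{\La}(M,M)},$$
and equality can occur for all $n$.

The proof does not use support varieties. Instead, we count the
parameters on which the middle term of an extension of $X^a$ by $Y^b$
depends, and let $a$ and $b$ grow. Over a tame algebra this number is at
most linear in $a$ and $b$, a principle found in work of de la Pe\~na
and Geiss (cf.\ \cite{Pena}, \cite{Geiss}), and the passage to
multiples is modelled on Tits' classical argument for quivers. The new
point is a lower bound for the number of parameters in which the
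homomorphisms from $Y$ to $X$ are taken into account, and in which the
endomorphisms of $Y$ only count modulo projectives. Stable endomorphism
rings do not change along the resolutions we consider, and this is what
makes the estimate uniform.

As an application, we describe the growth of modules and the
non-periodic stable Auslander--Reiten components over tame
selfinjective algebras. We also confirm, for these algebras, the
conjecture that an almost split sequence over a tame algebra has at
most five indecomposable middle terms (cf.\ \cite{PenaTakane}).

\section{Families of extensions}

We work over an algebraically closed field $k$, and $\La$ always denotes
a finite dimensional $k$-algebra, with Jacobson radical $J$. All modules
are finitely generated left modules, and $\dim$ means dimension over
$k$ when applied to a vector space. We write $\Omega X$ for the kernel
of a projective cover of a module $X$, and $\sHom_{\La}(X,Y)$ for the
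space of homomorphisms from $X$ to $Y$ modulo those which factor through
a projective module. The two numbers
$$[X,Y] \stackrel{\text{def}}{=} \dim \sHom_{\La}(X,Y), \qquad
c(X) \stackrel{\text{def}}{=} \dim \Ext_{\La}^1(X, \Omega X)$$
appear in all our estimates. Given $\xi \in \Ext_{\La}^1(X,Y)$ and
homomorphisms $u \colon Y \to Y'$ and $v \colon X' \to X$, we denote the
pushout by $u \xi$ and the pullback by $\xi v$.

By Drozd's theorem, the algebra $\La$ is not wild precisely when it is
of finite or tame representation type (cf.\ \cite{Drozd},
\cite[Corollary C]{Crawley}). This means that for every $d \ge 1$ there
are finitely many $\La$-$k[t]$-bimodules $B_j$, free of rank $d$ over
$k[t]$, such that every indecomposable $\La$-module of dimension $d$ is
isomorphic to $B_j \otimes_{k[t]} k[t]/(t- \lambda)$ for some $j$ and
some $\lambda \in k$. The finitely many exceptions allowed in the usual
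definition are included here as constant families.

We need two standard descriptions (cf.\ \cite{Gabriel}). First, the space
$\Ext_{\La}^1(X,Y)$ is the space of derivations $z \colon \La \to
\Hom_k(X,Y)$ modulo the inner ones. The class of $z$ is that of the
extension whose middle term $E_z$ is the vector space $Y \oplus X$, on
which $a \in \La$ acts as
$$\rho_z(a) = \begin{pmatrix} a_Y & z(a) \\ 0 & a_X \end{pmatrix}.$$
Pushouts and pullbacks correspond to composing the maps $z(a)$ with
homomorphisms. Second, the module structures on $k^d$ form a closed
subvariety $\mod_d \La$ of the vector space $\Hom_k(\La, \End_k(k^d))$,
and the isomorphism classes are the orbits of $\GL_d(k)$. The orbit of a
module $E$ is smooth and locally closed, and its tangent space at $E$ is
the space of inner derivations $\La \to \End_k(E)$. Indeed, the tangent
space contains the inner derivations, and both spaces have dimension
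$d^2 - \dim \End_{\La}(E)$.

The following subspace consists of the directions in which an extension
can be moved without changing its middle term to first order.

\begin{definition}
Let $\eta \in \Ext_{\La}^1(X,Y)$ be the class of an exact sequence
$$0 \to Y \xrightarrow{i} E \xrightarrow{p} X \to 0.$$
We define
$$K(\eta) \stackrel{\text{def}}{=} \{ \xi \in \Ext_{\La}^1(X,Y) \mid
i \xi p = 0 \text{ in } \Ext_{\La}^1(E,E) \}.$$
\end{definition}

Our first lemma shows that if $\La$ is not wild, then this subspace is
large for a suitable extension. It is a form of the parameter count in
\cite{Pena} and \cite{Geiss}.

\begin{lemma}\label{large}
Suppose $\La$ is not wild, and let $V$ be a subspace of
$\Ext_{\La}^1(X,Y)$. Then there is an element $\eta \in V$ with
$$\dim V/(V \cap K(\eta)) \le \dim X + \dim Y.$$
\end{lemma}

\begin{proof}
Put $d = \dim X + \dim Y$. A module of dimension $d$ is a direct sum of
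at most $d$ indecomposable modules. By forming direct sums of
one-parameter families, we therefore obtain finitely many morphisms of
varieties $\varphi_j \colon k^{r_j} \to \mod_d \La$, with $r_j \le d$,
such that every orbit meets the image of one of them.

Choose a linear space $Z$ of derivations $\La \to \Hom_k(X,Y)$ which
maps isomorphically onto $V$, and identify $Y \oplus X$ with $k^d$. The
set
$$C_j = \{ (z, \lambda) \in Z \times k^{r_j} \mid \rho_z \text{ and }
\varphi_j(\lambda) \text{ lie in the same orbit} \}$$
is the projection of a closed subset of $Z \times k^{r_j} \times
\GL_d(k)$, hence it is constructible. The images of the sets $C_j$ cover
$Z$, and so $\dim C_j \ge \dim Z$ for some $j$. By the theorem on
dimensions of fibres, the projection $C_j \to k^{r_j}$ has a nonempty
fibre of dimension at least $\dim Z - d$. In other words, there is an
orbit $\mathcal{O}$ for which the locally closed set
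$$Z_0 = \{ z \in Z \mid \rho_z \in \mathcal{O} \}$$
is nonempty and of dimension at least $\dim Z - d$.

Take a point $z$ on a component of $Z_0$ of maximal dimension, and let
$T \subseteq Z$ be the tangent space of the variety $Z_0$ at $z$. Then
$\dim T \ge \dim Z - d$. Let $\eta \in V$ be the class of $z$, with maps
$i \colon Y \to E_z$ and $p \colon E_z \to X$. The map $z' \mapsto
\rho_{z'}$ is affine linear, and its differential sends $w \in Z$ to the
derivation $a \mapsto i \circ w(a) \circ p$ of $\La$ into $\End_k(E_z)$.
Since $Z_0$ is mapped into $\mathcal{O}$, this derivation is inner for
every $w \in T$. Thus $T$ maps injectively into $V \cap K(\eta)$, and
the inequality follows.
\end{proof}

The second lemma gives an upper bound for the same subspace. It holds
for every algebra and every extension.

\begin{lemma}\label{small}
For every $\eta \in \Ext_{\La}^1(X,Y)$ there is a subspace $L$ of
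$\Ext_{\La}^1(X,Y)$ such that
$$K(\eta) \subseteq \End_{\La}(Y) \eta + L \quad \text{and} \quad
\dim L \le [Y,X] + c(X).$$
\end{lemma}

\begin{proof}
Let $E$, $i$ and $p$ be as in the definition, and let $\omega$ be the
class of the exact sequence
$$0 \to \Omega X \xrightarrow{j} P \xrightarrow{\pi} X \to 0,$$
in which $\pi$ is a projective cover. Choose $\sigma \colon P \to E$
with $p \sigma = \pi$, and let $f \colon \Omega X \to Y$ be the map with
$if = \sigma j$. Then $\eta = f \omega$.

The exact sequence
$$\Hom_{\La}(Y,E) \to \Ext_{\La}^1(X,E) \to \Ext_{\La}^1(E,E)$$
shows that $\xi$ belongs to $K(\eta)$ if and only if $i \xi = g \eta$
for some $g \colon Y \to E$. Hence the vector space
$$G = \{ (\xi,g) \in \Ext_{\La}^1(X,Y) \oplus \Hom_{\La}(Y,E) \mid
i \xi = g \eta \}$$
projects onto $K(\eta)$. Let $G_0$ be the kernel of the linear map $G
\to \sHom_{\La}(Y,X)$ which sends $(\xi,g)$ to the class of $pg$, and
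let $K_0$ be the image of $G_0$ in $K(\eta)$. The codimension of $K_0$
in $K(\eta)$ is at most $[Y,X]$. It is therefore enough to prove that
$$K_0 \subseteq \End_{\La}(Y) \eta + f \Ext_{\La}^1(X, \Omega X),$$
for then we may take $L$ to be the sum of $f \Ext_{\La}^1(X, \Omega X)$
and a complement of $K_0$ in $K(\eta)$.

Let $(\xi,g)$ be an element of $G_0$. Since $pg$ factors through a
projective module, there is a map $h \colon Y \to P$ with $pg = \pi h$.
Then $p(g - \sigma h)=0$, and so $g = iu + \sigma h$ for some $u \in
\End_{\La}(Y)$. Moreover, we have
$$\pi (h \eta) = pg \eta = pi \xi = 0,$$
which implies that $h \eta = j \theta$ for some $\theta \in
\Ext_{\La}^1(X, \Omega X)$. Consequently
$$i \xi = g \eta = iu \eta + \sigma j \theta = i(u \eta + f \theta).$$
The kernel of the map $\Ext_{\La}^1(X,Y) \to \Ext_{\La}^1(X,E)$ induced
by $i$ consists of the elements $\eta v = f(\omega v)$, with $v \in
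\End_{\La}(X)$. Hence $\xi = u \eta + f(\theta + \omega v)$ for such a
map $v$, as required.
\end{proof}

\section{Bounds for extension groups}

We now play the two lemmas against each other, under the following
assumption.

\begin{assumption}
In this section, the algebra $\La$ is not wild.
\end{assumption}

The bound in Lemma \ref{large} involves the dimensions of the modules,
which we cannot control along a resolution. However, this bound is
linear in the modules, whereas the one in Lemma \ref{small} is
quadratic. The dimensions therefore disappear when we pass to large
direct sums.

\begin{proposition}\label{key}
Let $X$ and $Y$ be modules, and let $\p$ be the ideal of $\End_{\La}(Y)$
consisting of the maps which factor through a projective module. Then
every $\End_{\La}(Y)$-submodule $V$ of $\Ext_{\La}^1(X,Y)$ satisfies
$$\dim V / \p V \le [Y,X] + 2 \sqrt{c(X) \, [Y,Y]}.$$
\end{proposition}

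\begin{proof}
Let $a$ and $b$ be positive integers. The elements of
$\Ext_{\La}^1(X^a,Y^b)$ are $b \times a$ matrices over
$\Ext_{\La}^1(X,Y)$. Let $V'$ and $U'$ be the subspaces of matrices with
entries in $V$ and $\p V$, respectively. By Lemma \ref{large}, there is
an element $\eta \in V'$ with
$$\dim V'/(V' \cap K(\eta)) \le a \dim X + b \dim Y.$$
An endomorphism of $Y^b$ which factors through a projective module has
its entries in $\p$, and so it sends $\eta$ into $U'$. The image of
$\End_{\La}(Y^b) \eta$ in $\Ext_{\La}^1(X^a,Y^b)/U'$ therefore has
dimension at most $b^2 [Y,Y]$. By Lemma \ref{small}, the image of
$K(\eta)$ in this quotient has dimension at most
$$b^2 [Y,Y] + [Y^b,X^a] + c(X^a) = b^2 [Y,Y] + ab [Y,X] + a^2 c(X).$$
Since $V'/U'$ has dimension $ab \dim V / \p V$, we obtain
$$ab \left ( \dim V / \p V - [Y,X] \right ) \le a^2 c(X) + b^2 [Y,Y] +
a \dim X + b \dim Y.$$
Now replace $(a,b)$ by $(ma,mb)$, divide by $m^2ab$, and let $m$ tend to
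infinity. This gives
$$\dim V / \p V - [Y,X] \le \frac{a}{b} \, c(X) + \frac{b}{a} \, [Y,Y].$$
The infimum of the right hand side, taken over all positive $a$ and $b$,
is $2 \sqrt{c(X) \, [Y,Y]}$.
\end{proof}

In order to apply this to syzygies, we recall some well known facts,
which are valid over any algebra (cf.\ \cite{AuslanderBridger}).

\begin{lemma}\label{syzygy}
If $\Ext_{\La}^1(X,\La)=0$, then the following hold:
\begin{itemize}
\item[(i)] $\dim \Ext_{\La}^1(X,Y) = [\Omega X,Y]$ for every module $Y$.
\item[(ii)] $[X,X] = c(X) = [\Omega X, \Omega X]$.
\item[(iii)] The module $\Omega X$ has no nonzero projective direct
summand.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P \to X$ be a projective cover. By assumption, every map from
$\Omega X$ to a projective module extends to $P$. Thus a map $\Omega X
\to Y$ factors through a projective module if and only if it extends to
$P$, and this proves (i). The first equality in (ii) follows from the
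exact sequence
$$\Hom_{\La}(X,P) \to \Hom_{\La}(X,X) \to \Ext_{\La}^1(X, \Omega X) \to
\Ext_{\La}^1(X,P) = 0,$$
and the second is a special case of (i). As for (iii), an epimorphism
from $\Omega X$ onto a projective module $Q$ extends to $P$. Since
$\Omega X \subseteq JP$, we get $Q = JQ$, and so $Q=0$.
\end{proof}

There are two situations in which Proposition \ref{key} bounds the whole
extension group: the ideal $\p$ may act trivially, or it may be
nilpotent.

\begin{corollary}\label{bounds}
For modules $X$ and $Y$, the following hold:
\begin{itemize}
\item[(i)] If $\Ext_{\La}^1(X,\La)=0$, then
$$\dim \Ext_{\La}^1(X,Y) \le [Y,X] + 2 \sqrt{[X,X] \, [Y,Y]}.$$
\item[(ii)] If $Y$ has no nonzero projective direct summand, and
$J^{\ell}=0$, then
$$\dim \Ext_{\La}^1(X,Y) \le \ell \left ( [Y,X] + 2 \sqrt{c(X) \, [Y,Y]}
\right ).$$
\end{itemize}
\end{corollary}

\begin{proof}
Put $V = \Ext_{\La}^1(X,Y)$. In (i) we have $\p V=0$, and $c(X) = [X,X]$
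by Lemma \ref{syzygy}, so the claim follows from Proposition \ref{key}.

In (ii), the module $Y$ does not map onto any indecomposable projective
module. Hence every map from $Y$ to a projective module $Q$ has its image
in $JQ$. Every element of $\p$ therefore maps $Y$ into $JY$, and so
$\p^{\ell}=0$. Now apply Proposition \ref{key} to each of the submodules
$V, \p V, \dots, \p^{\ell -1} V$, and add the inequalities.
\end{proof}

Over a selfinjective algebra, the first inequality applies to all pairs
of modules, and Auslander--Reiten duality turns it into a comparison
between cohomological degrees. We denote the Auslander--Reiten translate
by $\tau$, the duality $\Hom_k(-,k)$ by $D$, and the Nakayama functor $D
\Hom_{\La}(-,\La)$ by $\nu$. For a selfinjective algebra, the functor
$\nu$ is an exact autoequivalence of the module category, and $\tau
\simeq \Omega^2 \nu$ on the stable category (cf.\ \cite[Chapter
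IV]{ARS}).

\begin{proposition}\label{twosided}
If $\La$ is selfinjective, then
$$\left | \dim \Ext_{\La}^{n+2}(M,N) - \dim \Ext_{\La}^n(M, \nu N)
\right | \le 2 \sqrt{[M,M] \, [N,N]}$$
for all modules $M$ and $N$ and all $n \ge 1$.
\end{proposition}

\begin{proof}
Put $X = \Omega^{n+1} M$. Then
$$\dim \Ext_{\La}^{n+2}(M,N) = \dim \Ext_{\La}^1(X,N) = [\Omega X,N],$$
whereas the Auslander--Reiten formula $\Ext_{\La}^1(X, \tau N) \simeq D
\sHom_{\La}(N,X)$ gives
$$\dim \Ext_{\La}^n(M, \nu N) = \dim \Ext_{\La}^1(X, \tau N) = [N,X] =
\dim \Ext_{\La}^1(N, \Omega X).$$
Since $[X,X] = [\Omega X, \Omega X] = [M,M]$, the two required
inequalities follow from Corollary \ref{bounds}(i), applied to the pairs
$(X,N)$ and $(N, \Omega X)$.
\end{proof}

\section{Wild algebras and Betti numbers}

Let $M$ be a module with minimal projective resolution
$$\cdots \to P_2 \to P_1 \to P_0 \to M \to 0.$$
The \emph{Betti number} $\beta_n(M)$ is the number of summands in a
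decomposition of $P_n$ into indecomposable modules. The
\emph{complexity} $\cx M$ is the least integer $t \ge 0$ such that
$\beta_n(M) = O(n^{t-1})$, and it is infinite if there is no such
integer. Following \cite{BerghSolberg}, we write $\px M$ for the number
defined in the same way by a minimal injective resolution, and $\cx
(M,N)$ for the one defined by the sequence $\dim \Ext_{\La}^n(M,N)$.
Since $\dim \Hom_{\La}(P_n,N) \le \beta_n(M) \dim N$, we always have
$\cx (M,N) \le \cx M$.

Let $s$ be the number of isomorphism classes of simple modules, and let
$S$ be the direct sum of one module from each class. Then
$$\beta_n(M) = \dim \Ext_{\La}^n(M,S) \quad \text{and} \quad
\dim \Hom_{\La}(S,N) = \len ( \soc N)$$
for every module $N$. Finally, let $\ell$ be the Loewy length of $\La$,
and let $W$ be the cokernel of an injective envelope of the left module
$\La$.

Corollary \ref{bounds}(i) will bound $\beta_{n+2}(M)$ in terms of the
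socle of $P_n$. If $P_n$ is injective, then this socle has length
$\beta_n(M)$, but in general it can be longer. The following result
shows that, for the modules we consider, all but a bounded number of the
summands of $P_n$ are injective.

\begin{proposition}\label{injective}
Suppose $\La$ is not wild, and that $\Ext_{\La}^i(M,\La)=0$ for all $i
\ge 1$. Then for every $n \ge 1$, the number of non-injective summands
in a decomposition of $P_n$ into indecomposable modules is at most
$4 \ell \sqrt{c(W) \, [M,M]}$.
\end{proposition}

\begin{proof}
Write $M_n = \Omega^n M$, and note that Lemma \ref{syzygy} applies to
all of these modules. For $n \ge 1$, it shows that $M_n$ has no nonzero
projective direct summand, that $[M_n,M_n] = [M,M]$, and that
$$[M_n,W] = \dim \Ext_{\La}^1(M_{n-1},W) = \dim
\Ext_{\La}^2(M_{n-1},\La) = 0.$$
Corollary \ref{bounds}(ii), with $X=W$ and $Y=M_n$, now gives
$$\dim \Ext_{\La}^1(W,M_n) \le 2 \ell \sqrt{c(W) \, [M,M]}$$
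for all $n \ge 1$. From the exact sequence $0 \to M_{n+1} \to P_n \to M_n
\to 0$ we then obtain
$$\dim \Ext_{\La}^1(W,P_n) \le 4 \ell \sqrt{c(W) \, [M,M]}.$$
Let $Q$ be an indecomposable projective module which is not injective,
and let $I$ be its injective envelope. Then $I/Q$ is isomorphic to a
direct summand of $W$, and the sequence $0 \to Q \to I \to I/Q \to 0$
does not split. Hence $\Ext_{\La}^1(W,Q)$ is nonzero, and each
non-injective summand of $P_n$ contributes at least one to $\dim
\Ext_{\La}^1(W,P_n)$.
\end{proof}

We can now prove the estimate for Betti numbers. Note that the constant
$C$ depends only on the algebra.

\begin{theorem}\label{linear}
Suppose $\La$ is not wild, and put
$$C = 2 \sqrt{s} + 4 \ell \sqrt{c(W)} \dim \La.$$
If $M$ is a module with $\Ext_{\La}^i(M,\La)=0$ for all $i \ge 1$, then
$$\beta_{n+2}(M) \le \beta_n(M) + C \sqrt{[M,M]}$$
for all $n \ge 1$. If $\La$ is selfinjective, then $C = 2 \sqrt{s}$, and
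the inequality holds for every module $M$ and all $n \ge 0$.
\end{theorem}

\begin{proof}
Let $n \ge 0$, and put $X = \Omega^{n+1} M$. Then
$\Ext_{\La}^1(X,\La)=0$, and $[X,X]=[M,M]$ by Lemma \ref{syzygy}. Since
$[S,S] \le s$, Corollary \ref{bounds}(i) gives
$$\beta_{n+2}(M) = \dim \Ext_{\La}^1(X,S) \le [S,X] + 2 \sqrt{s [M,M]}.$$
The module $X$ is a submodule of $P_n$, and therefore
$$[S,X] \le \dim \Hom_{\La}(S,P_n) = \len ( \soc P_n ).$$
An indecomposable summand of $P_n$ has a simple socle if it is
injective, and in any case its socle has length at most $\dim \La$. For
$n \ge 1$, Proposition \ref{injective} thus shows that
$$\len ( \soc P_n ) \le \beta_n(M) + 4 \ell \sqrt{c(W) \, [M,M]} \dim
\La,$$
and the first statement follows. If $\La$ is selfinjective, then $W=0$,
the hypothesis on $M$ is automatic, and $\len ( \soc P_n ) = \beta_n(M)$
for all $n \ge 0$.
\end{proof}

The wildness criterion follows at once.

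\begin{theorem}\label{wild}
Let $\La$ be a finite dimensional algebra over an algebraically closed
field, and let $M$ be a $\La$-module such that
\begin{itemize}
\item[(i)] $\cx M \ge 3$,
\item[(ii)] $\Ext_{\La}^n(M,\La)=0$ for $n \gg 0$.
\end{itemize}
Then $\La$ is wild.
\end{theorem}

\begin{proof}
Replacing $M$ by a syzygy does not change its complexity, so we may
assume that $\Ext_{\La}^n(M,\La)=0$ for all $n \ge 1$. If $\La$ is not
wild, then by Theorem \ref{linear} the differences $\beta_{n+2}(M) -
\beta_n(M)$ are bounded above. Hence $\beta_n(M) = O(n)$, and this
contradicts (i).
\end{proof}

The duality $D$ takes minimal injective resolutions to minimal
projective resolutions, and $\La^{\op}$ is wild if and only if $\La$ is.
We therefore also have the dual criterion.

\begin{corollary}\label{dual}
If $\La$ has a module $M$ with $\px M \ge 3$ and $\Ext_{\La}^n(D
\La,M)=0$ for $n \gg 0$, then $\La$ is wild.
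\end{corollary}

Recall that $\La$ is \emph{Gorenstein} if it has finite injective
dimension both as a left and as a right module over itself. The
vanishing conditions in Theorem \ref{wild} and Corollary \ref{dual} then
hold for all modules, and we obtain the following.

\begin{corollary}\label{gorenstein}
Suppose $\La$ is Gorenstein, for example selfinjective. If one of the
numbers $\cx M$, $\px M$ and $\cx (M,N)$ is at least three for some
modules $M$ and $N$, then $\La$ is wild.
\end{corollary}

This contains Rickard's statement, and it shows that the finite
generation hypotheses in \cite[Theorem 4.1]{BerghSolberg} and
\cite[Theorem 2.1]{FW2} can be deleted. The same is true of
\cite[Theorem 3.1]{BEPW}, since a finite exact module category over a
finite tensor category is equivalent to the module category of a
selfinjective algebra (cf.\ \cite[Section 2]{BEPW}). In particular, a
finite dimensional Hopf algebra $H$ is wild unless $\dim \Ext_H^n(k,k) =
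O(n)$.

We turn to Auslander--Reiten theory. Modules of finite complexity over
selfinjective algebras were studied from this point of view in
\cite{GreenZacharia} and \cite{KernerZacharia}, and by Corollary
\ref{gorenstein} those results apply to all modules over a tame
selfinjective algebra. Part (iii) below is the selfinjective case of the
conjecture on middle terms considered in \cite{PenaTakane}. We give a
direct proof of it.

\begin{corollary}\label{AR}
Suppose $\La$ is selfinjective and not wild. Then the following hold:
\begin{itemize}
\item[(i)] An indecomposable nonprojective module is either
$\tau$-periodic or of complexity exactly two.
\item[(ii)] A component of the stable Auslander--Reiten quiver without
$\tau$-periodic modules is of the form $\mathbb{Z} \Delta$, where
$\Delta$ is of Euclidean type or of type $A_{\infty}$,
$A_{\infty}^{\infty}$ or $D_{\infty}$.
\item[(iii)] The middle term of an almost split sequence is a direct sum
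of at most five indecomposable modules. If there are five, then exactly
one of them is projective.
\end{itemize}
\end{corollary}

\begin{proof}
For an indecomposable nonprojective module $N$, the modules $\tau^n N$
and $\Omega^{2n} N$ have the same length. By Theorem \ref{linear}, this
length is $O(n)$.

For (i), suppose that $\cx N \ne 2$. Then $\cx N \le 1$, and so the
modules $\tau^n N$ with $n \ge 0$ have bounded dimension. By
\cite[Theorem D]{Crawley}, in each dimension all but finitely many
indecomposable modules are isomorphic to their translates. If $N$ were
not $\tau$-periodic, then the modules $\tau^n N$ would be infinitely many
exceptions.

The main theorem of \cite{KernerZacharia} states that, over any
selfinjective algebra, a stable component which contains a module of
finite complexity and no $\tau$-periodic module has the form given in
(ii). Since all modules have finite complexity, this proves (ii).

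For (iii), consider an almost split sequence
$$0 \to \tau X \to Q \oplus E_1^{m_1} \oplus \cdots \oplus E_r^{m_r} \to
X \to 0,$$
where $Q$ is projective, and the $E_i$ are indecomposable, nonprojective
and pairwise nonisomorphic. The module $Q$ is zero or indecomposable
(cf.\ \cite[Proposition V.5.5]{ARS}), so it suffices to prove that
$\sum m_i^2 \le 4$. For $0<t<1$ and an indecomposable nonprojective
module $N$, the series
$$f(N) = \sum_{n=0}^{\infty} t^n \len ( \tau^n N )$$
converges, and $f(N) = \len (N) + t f( \tau N)$. In particular $f(N) +
f(\tau N) \le (1+t^{-1}) f(N)$. Now $\tau$ is an automorphism of the
stable Auslander--Reiten quiver, and $k$ is algebraically closed. Hence
$\tau^n E_i$ has multiplicity $m_i$ in the middle term of the almost
split sequence ending in $\tau^n X$, and $\tau^{n+1} X$ has multiplicity
$m_i$ in the middle term of the one ending in $\tau^n E_i$. Comparing
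lengths and summing over $n$, we get
$$\sum_{i=1}^r m_i f(E_i) \le (1+t^{-1}) f(X) \quad \text{and} \quad
m_i f( \tau X) \le (1+t^{-1}) f(E_i).$$
Therefore
$$\sum_{i=1}^r m_i^2 \le (1+t^{-1})^2 \frac{f(X)}{f( \tau X)} =
(1+t^{-1})^2 \left ( t + \frac{\len (X)}{f( \tau X)} \right ).$$
Since $f( \tau X) \ge (1-t)^{-1}$, the right hand side tends to $4$ as
$t$ tends to $1$.
\end{proof}

Two examples show the limits of these results. In the first, the
estimate in Theorem \ref{linear} is attained.

\begin{example}
Let $\La$ be a local selfinjective algebra which is not wild, and let $k$
be its simple module. Then $\beta_0(k)=1$, and $\beta_1(k) \le 2$ since
the algebra $k[x,y,z]/(x,y,z)^2$ is wild. Here $s=1$ and $[k,k] \le 1$,
so Theorem \ref{linear} gives $\beta_{n+2}(k) \le \beta_n(k)+2$. Thus
$$\dim \Ext_{\La}^n(k,k) \le n+1$$
for all $n \ge 0$, and a single degree in which this fails proves that a
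local selfinjective algebra is wild. For the tame algebra
$k[x,y]/(x^2,y^2)$, equality holds in every degree. Hence neither the
constant $2 \sqrt{s}$ in Theorem \ref{linear} nor the number three in
Theorem \ref{wild} can be lowered in general.
\end{example}

The second example shows that condition (ii) in Theorem \ref{wild} cannot
be omitted, even for modules of finite complexity.

\begin{example}
Consider the quiver with vertices $1, \dots, r$, a loop at every vertex,
and an arrow $i \to i+1$ for every $i<r$. Let $\La$ be its path algebra
modulo all paths of length two. The separated quiver is of Dynkin type
$A_{2r}$, and so $\La$ is of finite representation type (cf.\
\cite[Theorem X.2.6]{ARS}). For $M = \La / J$, both $\beta_n(M)$ and $\dim
\Ext_{\La}^n(M,M)$ equal the number of paths of length $n$ in the quiver,
which is
$$\sum_{m=0}^{r-1} (r-m) \binom{n}{m}.$$
Consequently $\cx M = \cx (M,M) = r$, and this can be any positive
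integer.
\end{example}

\end{document}
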